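# The geometric monodromy of periodic Higgs bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sun, Yang and Zuo attach a projective mod $p$ representation to a twisted periodic Higgs bundle, and prove that it is geometrically absolutely irreducible when rank and degree are coprime. We replace coprimality by a necessary and sufficient condition. In the stable case we show that the geometric representation determines the Higgs bundle up to twist, and we find its field of definition and, in rank two, its image. We also prove that its essential dimension at $p$ is at least the rank of the Higgs field. As an application, we prove the conjecture of Brosnan and Fakhruddin on congruence covers for the cohomology of every smooth projective family.

## 1. Results

Let $p$ be an odd prime, $k=\overline{\mathbb F}_p$, $W=W(k)$ and $K=W[1/p]$. Let $X/W$ be smooth and proper, with connected special fibre $X_k$ of dimension $d$, and let $D\subset X$ be a relative simple normal crossings divisor. Higgs fields and connections have logarithmic poles along $D$. Degrees and slopes refer to a fixed polarization of $X_k$. Put $\pi=\pi_1((X\setminus D)_{\bar K})$.

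A *flow* means a twisted $f$-periodic Higgs–de Rham flow of level at most $p-2$, as in [SYZ]. It consists of:

- rank $r$ Higgs bundles $(E_i,\theta_i)$ on $X_k$, for $0\le i\le f$;
- Griffiths-transverse filtrations with weights in $[0,p-2]$ on the inverse Cartier transforms $V_i=C^{-1}(E_i,\theta_i)$, for $i<f$, with $\operatorname{Gr}V_i=(E_{i+1},\theta_{i+1})$;
- a line bundle $\mathcal L$ and a Higgs isomorphism $E_f\otimes\mathcal L\cong E_0$.

All $E_i$ are then semistable [SYZ]. Put $q=p^f$. We write
$$\rho:\pi\to \mathrm{PGL}_r(\mathbb F_q)$$
for the contragredient of the representation that [SYZ] attaches to the flow, restricted to $\pi$.

Call the flow *primitive* if no $E_i$ with $0<i<f$ is isomorphic, as a Higgs bundle, to a twist of $E_0$ by a line bundle. Every flow can be truncated to a primitive one with the same $E_0$. Let $\delta$ be the generic rank of
$$(\theta_0,\dots,\theta_{f-1}):T_{X_k}(-\log D)\to\textstyle\bigoplus_i \mathcal End(E_i).$$

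### Previous results

The main existence theorem of Sun, Yang and Zuo [SYZ, Theorem 0.5] starts from a semistable graded Higgs bundle over a finite field, of rank $r\le p-1$ and discriminant zero. They show, building on [LSZ] and work of Langer, that its Higgs–de Rham flow becomes twisted periodic. They conclude that $\rho$ is absolutely irreducible if rank and degree are coprime. Their abstract announces irreducibility for stable periodic bundles, but the theorem and its proof assume coprimality.

For the *arithmetic* fundamental group, in the untwisted case, stability is equivalent to irreducibility by Sheng and Zuo [SZ]. With $p$-adic rather than mod $p$ coefficients, Liu and Yang [LY] relate the geometric irreducibility and geometric isomorphism class of a log crystalline local system to its $F$-isocrystal.

### The new results

Write $\operatorname{ed}(\rho;p)$ for the essential dimension at $p$ of the cover defined by $\rho$. This is the least transcendence degree of a field to which the cover descends, after an extension of the function field of degree prime to $p$.

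**Theorem A.** *Consider a flow of any rank and degree.*

1. *For $0<\ell<r$, the representation $\rho\otimes k$ has an invariant subspace of dimension $\ell$ if and only if $E_0$ has a Higgs subsheaf of rank $\ell$ and slope $\mu(E_0)$. In particular, $\rho$ is absolutely irreducible if and only if $(E_0,\theta_0)$ is stable.*
2. *Suppose $E_0$ is stable. If a second flow, of any period, has representation conjugate to $\rho$ in $\mathrm{PGL}_r(k)$, then its initial Higgs bundle is a twist of $(E_0,\theta_0)$ by a line bundle.*
3. *Suppose $E_0$ is stable and the flow is primitive. Then the Frobenius twists $\rho,\rho^{(p)},\dots,\rho^{(p^{f-1})}$ are pairwise non-conjugate. So $\mathbb F_q$ is the smallest field of definition of $\rho$.*
4. *One has $\operatorname{ed}(\rho;p)\ge\delta$.*
5. *In the situation of (3), suppose $r=2$, $\delta>0$ and $q\ne9$. Then $\rho(\pi)\supseteq\mathrm{PSL}_2(\mathbb F_q)$.*

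**Corollary.** *Drop the coprimality hypothesis from [SYZ, Theorem 0.5], and let $E$ be the initial Higgs bundle. Theorem A applies to the resulting representation, and every invariant subspace of $\rho\otimes k$ has dimension divisible by $r/\gcd(r,\deg E)$.*

*Proof.* The preperiodicity theorem of [SYZ] does not use coprimality. Each step of the flow multiplies the degree by $p$, which is prime to $r$. By (1), an invariant subspace of dimension $\ell$ forces $r\mid\ell\deg E_0$, hence $r\mid \ell\deg E$. ∎

The coprime case of the corollary is the irreducibility statement of [SYZ]. Parts (2)–(5) strengthen it even in that case. For example, [SYZ] constructs infinitely many stable periodic Higgs fields on $\mathcal O\oplus\mathcal O(1)$ over $\mathbb P^1$ with at least four marked points. By Theorem A they give pairwise non-conjugate geometric representations, and one of exact period $f$ has image $\mathrm{PSL}_2(\mathbb F_{p^f})$ or $\mathrm{PGL}_2(\mathbb F_{p^f})$ when $p^f\neq 9$.

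Part (4) and its proof also give a result over $\mathbb C$.

**Theorem B.** *Let $g:\mathcal Y\to X$ be a smooth projective morphism of smooth connected complex varieties, let $\mathbb H=R^jg_*\mathbb Z/\text{torsion}$, and let $\delta$ be the dimension of the image of its period map. There is an integer $N$ such that $\operatorname{ed}(\mathbb H/p^n;p)\ge\delta$ for every prime power $p^n\ge N$.*

Brosnan and Fakhruddin conjectured this for all integral variations of Hodge structure [BF, Conjecture 1]. Earlier results cover moduli of curves and various locally symmetric varieties and their subvarieties [FKW1, BF, FKW2]. Nori proved the analogue for the integral local system itself [BF, appendix].

We do not treat general variations of Hodge structure. We also keep the bound $p-2$ on the level, and the bound $r\le p-1$ for the existence of a flow.

The proofs rest on estimates for a period matrix. The descent step is Tate's method [Ta], as used in the $p$-adic Simpson correspondence [Fa2]. Plücker coordinates are used for a similar purpose in [LY]. Bounding essential dimension by reduction mod $p$ goes back to [FKW1], and generic discs go back to Dwork.

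## 2. A descent lemma

This section allows $p=2$. Normalize $v(p)=1$ and put $e=1/(p-1)$, so that $pe=1+e$. In the tilt $\mathbb C_p^\flat$ fix
$$t=(-p)^\flat,\qquad \varepsilon=(1,\zeta_p,\zeta_{p^2},\dots),\qquad \lambda=(\varepsilon-1)/t .$$
Then $v(t)=1$, $v(\varepsilon-1)=pe$ and $v(\lambda)=e$.

The valuation of a matrix is the least valuation of an entry. We write $A\equiv_bA'$ for $v(A-A')\ge b$. A bar denotes reduction modulo the maximal ideal, and $A^{(p)}$ is the entrywise $p$-th power.

Let $C\supseteq\mathbb C_p$ be complete and algebraically closed. A *Gauss field* over $C$ is a finite unramified extension $F$ of the completion of $C(T_1,\dots,T_d)$ for the Gauss norm. The derivations $\partial_i=T_i\,\partial/\partial T_i$ preserve $\mathcal O_F$. The value group is divisible, so by Ostrowski's defect theorem every extension of degree prime to $p$ is unramified, hence again a Gauss field.

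Let $L$ be a completed algebraic closure of $F$. Choose systems of $p$-power roots $T_i^\flat$, and define $c:G_F\twoheadrightarrow\mathbb Z_p^d$ by $\sigma T_i^\flat=\varepsilon^{c_i(\sigma)}T_i^\flat$. Let $G_\infty=\ker c$, and let $\gamma_1,\dots,\gamma_d\in G_F$ map to the standard basis. The field $F_\infty=L^{G_\infty}$ is perfectoid [Sc1], and
$$\mathcal O_{F_\infty}=\widehat{\bigoplus}_\alpha\mathcal O_F\,T^\alpha,\qquad \mathcal O^\flat_{F_\infty}=\widehat{\bigoplus}_\alpha B\,(T^\flat)^\alpha,\qquad \alpha\in(\mathbb Z[1/p]\cap[0,1))^d .$$
Here $B$ is the valuation ring of the unramified extension of the completion of $C^\flat(T^\flat)$ for which $B/t=\mathcal O_F/p$. The group $G_F$ preserves $B$ and acts trivially on $B/(\varepsilon-1)$. This is clear on the $T_i^\flat$ and follows for $B$ by étaleness.

**Lemma 1.** *Let $e<b<b'$ and $b\le pe$. Let $U_i=1+\lambda N_i$, where $N_i$ is a square matrix over $B$ with nilpotent reduction. Suppose a vector $s$ over $\mathcal O_L^\flat$ satisfies*
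$$\sigma s\equiv_{b'}s\quad(\sigma\in G_\infty),\qquad \gamma_is\equiv_bU_is\quad(1\le i\le d).$$
*Then there is a vector $s_0$ over $B$ with $s_0\equiv_{b-e}s$ and $(U_i-1)s_0\equiv_b0$ for all $i$.*

*The same holds with $\mathcal O_L,\ \mathcal O_F,\ \zeta_p-1$ in place of $\mathcal O_L^\flat,\ B,\ \lambda$, without the restriction $b\le pe$.*

*Proof.* By approximation we may assume that $s$ is defined over a finite Galois extension of $F_\infty^\flat$. By almost purity this extension contains an integral element $u$ with $v(\operatorname{Tr}u)\le b'-b$. Then $s'=\operatorname{Tr}(us)/\operatorname{Tr}(u)$ is defined over $F_\infty^\flat$, and $s'\equiv_bs$.

Write $s'=\sum s_\alpha(T^\flat)^\alpha$. Since $\gamma_i$ acts trivially on $B/t^b$, we get
$$(\varepsilon^{\alpha_i}-U_i)s_\alpha\equiv_b0 .$$
If $\alpha_i\ne0$, then $v(\varepsilon^{\alpha_i}-1)\le e$. So $\varepsilon^{\alpha_i}-U_i$ is $\varepsilon^{\alpha_i}-1$ times an integral matrix with unipotent reduction. Hence $s_\alpha\equiv_{b-e}0$ for $\alpha\neq0$, and $s_0$ has the required properties.

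The untilted proof is the same, with roots of unity in place of $\varepsilon^{\alpha_i}$. There $\gamma_i$ acts trivially on all of $\mathcal O_F$. ∎

## 3. The period matrix

### Charts

Let $F$ be the completion of $\mathbb C_p(X)$ at the generic point of $X_k$. Its residue field is $\kappa=k(X_k)$. Fix its completed algebraic closure $L$, which serves as the base point of $\pi$.

A *chart* is an affine open of $X$ meeting $X_k$, with étale coordinates $T_1,\dots,T_d$ such that $T_1\cdots T_d$ defines $D$, and with trivializations of $\mathcal L$ and of the graded pieces of the $V_i$. Each chart makes $F$ a Gauss field.

Let $R$ be the $p$-adic completion of the ring of the chart. Let $\bar R\subset\mathcal O_L$ be the union of the finite normal $R$-subalgebras that are étale over $R[1/(pT_1\cdots T_d)]$. Put
$$S=\bar R^\flat,\qquad G_R=\operatorname{Gal}(\bar R/R\,\mathcal O_{\bar K}).$$
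The ring $S$ is $t$-adically complete, with $S/t=\bar R/p$. We have maps $G_F\to G_R\to\pi$ and $S\to\mathcal O_L^\flat$. Valuations on $S[1/t]$ are computed through the latter.

We need the following maximum principle:
$$u\in S[1/t]\ \text{ lies in } S\iff v(\sigma u)\ge0\ \text{ for all }\sigma\in G_R. \tag{3.1}$$
Indeed, $G_R$ permutes transitively the height one primes above $p$ at each finite Galois level of $\bar R$. By normality, an element of $\bar R$ whose conjugates all have valuation at least $1$ is divisible by $p$. Hence such an element of $S$ is divisible by $t$. Iterating gives (3.1).

In particular, every idempotent of $S[1/t]$ lies in $S$. Since $\bar R$ is a domain that is henselian along $p$, the ring $S/t$ has no nontrivial idempotents. So $\operatorname{Spec}S[1/t]$ is connected.

### The representation

On a chart, the Frobenius lift $T_i\mapsto T_i^p$ identifies $V_i$ with $\mathrm{Fr}^*E_i$, and $M=\bigoplus_{i<f}V_i$ is a Fontaine–Faltings module. Choose filtered bases of the $V_i$. Together they form a basis $(m_b)$ of $M$ with weights $w_b$. Put $t^w=\operatorname{diag}(t^{w_b})$. The Frobenius pullbacks of the classes of the $m_b$ in $\operatorname{Gr}M$ form a second basis of $M$, with matrix $A\in\mathrm{GL}_{rf}(R/p)$.

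A *lift* is a $k$-algebra map $\kappa\to\mathcal O_L^\flat$ lifting $\kappa\to\mathcal O_L/p$. By étaleness, a lift amounts to a choice of lifts of the $T_i$. Let $h$ be the lift with $h(T_i)=T_i^\flat$. It maps $R/p$ into $S$ and $\kappa$ into $B$.

We use the following description of $\rho$. It is the construction of [Fa1, §II], with the logarithmic details in [LYZ] and the twisted gluing in [SYZ].

**(F1)** The module $\mathbb D(M)$ consists of the $h$-linear maps $x:M\to S/t^p$ with $x(m_b)=t^{w_b}y_b$, where the row vector $y$ satisfies
$$y^{(p)}\equiv y\,t^w\,h(A)\pmod{t^p}.$$
It is an $r$-dimensional $\mathbb F_q$-vector space, with $a\in\mathbb F_q$ acting on $x|_{V_i}$ by $a^{p^i}$.

Faltings uses $A_{\rm cris}/p$ as the target. Its quotient by $\mathrm{Fil}^p$ is $S/t^p$, with divided Frobenius $t^wy\mapsto y^p$. Both targets give the same module, since the divided Frobenii of weight at most $p-2$ kill $\mathrm{Fil}^p$.

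**(F2)** For each lift $h'$, Taylor's formula gives an $h'$-linear map to $\mathcal O_L^\flat/t^p$:
$$x_{h'}(m)=\sum_{|I|<p}\frac{(h'(T)/h(T)-1)^I}{I!}\;x\big(T^I\nabla(\partial/\partial T)^Im\big).$$
The same formula relates $x_{h'}$ and $x_{h''}$ for any two lifts. The action of $G_R$ satisfies $(\sigma x)_{\sigma h}=\sigma\circ x$.

**(F3)** The spaces $\mathbb D(M)$ of two charts are identified by $x\mapsto x_{h'}$, where $h'$ belongs to the second chart, followed by multiplication by a unit of $\mathcal O_L^\flat$ on each $V_i$. These units account for the change of trivialization of $\mathcal L$. The projectivized actions glue under these identifications.

Choose $\mathbb F_q$-bases $\mathbf x=(x_1,\dots,x_r)^{\mathsf T}$ compatibly with (F3). On $G_R$, the representation $\rho$ then has a linear lift given by $\sigma\mathbf x=\rho(\sigma)^{-1}\mathbf x$. By (F1), starting the flow at $E_i$ replaces $\rho$ by $\rho^{(p^i)}$.

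Now consider the summand $V_{f-1}$, whose associated graded is $E_0$ on the chart. Let $m_1,\dots,m_r$ be its basis. Let $\Theta_i$ be the matrix of $\theta_0(\partial_i)$, and let $\nabla_I$ be the matrix of $T^I\nabla(\partial/\partial T)^I$. For two lifts put
$$U(h',h'')=\sum_{|I|<p}\frac{u^I}{I!}\;t^{|I|}\,t^wh'(\nabla_I)t^{-w},\qquad u_i=\frac{h''(T_i)/h'(T_i)-1}{t}.$$
By Griffiths transversality,
$$t^{|I|}\,t^wh'(\nabla_I)t^{-w}\equiv_1h'(\Theta^I). \tag{3.2}$$
So $U(h',h'')$ is integral. Modulo $t$ it is the identity plus a matrix that strictly lowers weights.

The matrix $Y_{h'}=\big(t^{-w_b}(x_j)_{h'}(m_b)\big)_{j,b}$ is well defined modulo $t^2$, because $w_b\le p-2$. By (F2),
$$Y_{h''}\equiv_2Y_{h'}\,U(h',h''). \tag{3.3}$$

**Lemma 2.** *The matrix $Y_h$ has a representative $Y\in M_r(S)\cap\mathrm{GL}_r(S[1/t])$ with the following properties.*

*(a) One has $v(Y^{-1})\ge e-1$. Moreover, there is $\eta\in(0,e)$ such that*
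$$v(Yn)\le v(n)+1-e-\eta$$
*for every nonzero column $n$, over any valued extension of $L^\flat$, whose entries of weight $p-2$ vanish.*

*(b) For $\sigma\in G_R$, the matrix $J(\sigma)=Y^{-1}\rho(\sigma)^{(1/p)}\sigma(Y)$ satisfies $J(\sigma)\equiv_{pe}U(h,\sigma h)$.*

*(c) If $Y'$ belongs to a second chart, then $Y^{-1}Y'\in\mathrm{GL}_r(\mathcal O_L^\flat)$. Up to a scalar, the reduction of $(Y^{-1}Y')^{(p)}$ is the transition matrix between the two bases of $V_0=\mathrm{Fr}^*E_0$.*

*Proof.* View $x\in\mathbb D(M)$ as a row vector. It is fixed modulo $t^p$ by the map $x\mapsto(xt^{-w})^{(p)}h(A)^{-1}$. For $n\geq p$, this map turns congruences modulo $t^n$ into congruences modulo $t^{p(n-p+2)}$, and $p(n-p+2)\ge n+p$. So $x$ lifts to a unique fixed point. Thus $\mathbb D(M)$ is the set of exact solutions in $S^{rf}$ of
$$y^{(p)}=y\,t^wh(A).$$

These equations define a finite étale scheme of degree $p^{rf}$ over the connected scheme $\operatorname{Spec}S[1/t]$. Hence the $p^{rf}$ solutions stay distinct in $L^\flat$ and are all the solutions there. By Lang's theorem they span $(L^\flat)^{rf}$.

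Let $Y_i$ be the matrix of the $V_i$-components of the solutions belonging to $x_1,\dots,x_r$. It is therefore invertible over $L^\flat$. With indices modulo $f$, and $A_i$ the relevant block of $A$,
$$Y_i^{(p)}=Y_{i+1}\,t^w\,h(A_i). \tag{3.4}$$
Put $Y=Y_{f-1}$. Taking determinants around the cycle gives $(\det Y)^q=u\det Y$ for a unit $u$ of $S[1/t]$. So $(\det Y)^{q-1}/u$ is a nonzero idempotent, hence equal to $1$. Thus $Y\in\mathrm{GL}_r(S[1/t])$.

(a) Put $Q_i=t^{1-e}Y_i^{-1}$. Equation (3.4) becomes
$$h(A_i)\,Q_i^{(p)}=t^{\,p-2-w}\,Q_{i+1}.$$
Hence $p\min_i v(Q_i)\ge\min_i v(Q_i)$, so all $Q_i$ are integral. This is the first assertion.

Let $P$ be the projection onto the coordinates of weight $p-2$. Reducing the last equation gives
$$\operatorname{rk}\bar Q_i=\operatorname{rk}(P\bar Q_{i+1})\le\operatorname{rk}\bar Q_{i+1}.$$
By periodicity equality holds throughout. So $\operatorname{im}\bar Q_i\cap\ker P=0$ for every $i$.

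Suppose $v(n)=0$, $Pn=0$ and $v(Yn)\ge1-e$. Then $n=Q_{f-1}(t^{e-1}Yn)$ reduces to a nonzero element of that intersection, which is impossible. So the submatrix of $Y$ formed by the columns of weight less than $p-2$ has all its elementary divisors of valuation less than $1-e$. This gives $\eta$.

(b) By (F2) and (3.3), $\rho(\sigma)^{(1/p)}\sigma(Y)\equiv_2Y\,U(h,\sigma h)$. Multiply by $Y^{-1}$ and use $2+(e-1)=pe$.

(c) Modulo $t^p$, the matrix $Y^{(p)}$ lists the values of the $x_j$ on the basis of $V_0=\mathrm{Fr}^*E_0$. By (F3), $Y'^{(p)}\equiv_p u\,Y^{(p)}G$, where $u$ is a scalar unit and $G$ is an integral matrix reducing to the transition matrix. By (a), the inverse of $Y^{(p)}$ has valuation greater than $-p$. The claim follows. ∎

## 4. Invariant tensors: proof of A(1)–(3)

The next proposition requires no bound on the weights of the tensor construction $\tau$.

**Proposition 3.** *Let $\tau$ be an algebraic representation of $\mathrm{PGL}_r$ and $\mathcal C\subset\tau$ a closed invariant cone, both defined over $\mathbb F_p$. Suppose $\rho(\pi)$ fixes a nonzero $\xi\in\mathcal C(k)$. Then $\tau(V_0)$ has a nonzero global section which, on every chart, is the Frobenius pullback of a section of $\tau(E_0)$ that lies in $\mathcal C$ and is killed by the Higgs field.*

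*The same holds for two flows and the group $\mathrm{PGL}_r\times\mathrm{PGL}_r$.*

*Proof.* By Lemma 2(c), the valuation of $\tau(Y)^{-1}\xi^{(1/p)}$ does not depend on the chart. Choose $a\in\mathbb C_p^\flat$ so that
$$s=a\,\tau(Y)^{-1}\xi^{(1/p)}$$
has valuation $0$. For $\sigma\in G_R$, the invariance of $\xi$ gives
$$\sigma s=\tau(J(\sigma))^{-1}s .$$
By Lemma 2(b), $J(\sigma)\in\mathrm{GL}_r(\mathcal O_L^\flat)$. So all conjugates of $s$ are integral, and $s$ has entries in $S$ by (3.1). In particular, $\bar s$ is integral over $R/p$.

Lemma 2(b) and (3.2) also give
$$J(\sigma)\equiv_{pe}1\quad(\sigma\in G_\infty),\qquad J(\gamma_i)\equiv_{2e}1+\lambda h(\Theta_i).$$
The matrices $d\tau(\Theta_i)$ are nilpotent. Apply Lemma 1 with $b=2e$, $b'=pe$ and $U_i=1-\lambda\,d\tau(h(\Theta_i))$. It shows that $\bar s$ has entries in $\kappa$ and that $d\tau(\Theta_i)\bar s=0$.

Since $R/p$ is normal, $\bar s$ is a nonzero regular section of $\tau(E_0)$ on the chart. It lies in $\mathcal C$, because $\mathcal C$ is a closed invariant cone. By Lemma 2(c), the sections $\bar s^{(p)}$ glue to a section of $\tau(V_0)$.

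For two flows, use the pair of period matrices. ∎

Recall that $C^{-1}$ is exact, is locally Frobenius pullback, and multiplies degrees by $p$.

**Proof of (1), from subspaces to subsheaves.** Suppose there is an invariant subspace of dimension $\ell$. Its Plücker vector gives a $\pi$-stable line in $(\Lambda^\ell)^{\otimes r}\otimes\det^{-\ell}$. Since $\rho(\pi)$ is finite, for some $n\geq1$ it gives a fixed vector in
$$\tau=\big((\Lambda^\ell)^{\otimes r}\otimes{\det}^{-\ell}\big)^{\otimes n}.$$
Let $\mathcal C$ be the cone over the Grassmannian, which is a closed subscheme of $\mathbb P(\tau)$.

Proposition 3 yields an $\ell$-dimensional subspace of the generic fibre of $E_0$. The vector fields induced by the $\Theta_i$ vanish at this point of the Grassmannian, so the subspace is $\theta_0$-stable. Let $N\subset E_0$ be the corresponding saturated Higgs subsheaf.

Outside codimension two, $(\det C^{-1}N)^{rn}\otimes(\det V_0)^{-\ell n}$ is a line subbundle of $\tau(V_0)$. It contains the nonzero section of Proposition 3. Therefore
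$$pn\,(r\deg N-\ell\deg E_0)\ge0 .$$
Semistability gives $\mu(N)=\mu(E_0)$. ∎

The converse uses the following lemma.

**Lemma 4.** *If finitely many charts cover $X_k$ outside codimension two, then their groups $\rho(G_R)$ generate $\Gamma=\rho(\pi)$.*

*Proof.* Take a finite extension $K'/K$ over which the $\Gamma$-cover is defined, so large that $\operatorname{Gal}(\bar R/R\,\mathcal O_{K'})$ has image $\rho(G_R)$ for each chart. Let $X'$ be the normalization of $X_{\mathcal O_{K'}}$ in the cover.

Its special fibre is connected by Zariski's theorem. It is cut out by one equation in a normal excellent scheme. So it stays connected after removal of a closed subset of codimension at least two, by Grothendieck's connectedness theorem [SGA2, XIII 2.1].

The group $\Gamma$ permutes the irreducible components of the special fibre transitively, and $v$ singles out one component $X'_0$. Over a chart, $\rho(G_R)$ is the stabilizer of the connected component containing the generic point of $X'_0$, since $R$ is henselian along $p$. So if $\gamma X_0'$ and $\gamma'X_0'$ meet over that chart, then $\gamma^{-1}\gamma'\in\rho(G_R)$. Connectedness proves the lemma. ∎

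**Proof of (1), from subsheaves to subspaces.** Let $N=N_0\subset E_0$ be a saturated Higgs subsheaf of rank $\ell$ and slope $\mu(E_0)$. Using the induced filtrations, put $N_{i+1}=\operatorname{Gr}C^{-1}N_i\subset E_{i+1}$. Then $\mu(N_i)=\mu(E_i)$. By semistability, each $N_i$ is a subbundle outside codimension two.

Let $\Phi(N)$ be the saturation of $N_f\otimes\mathcal L$ in $E_0$. The iterates of $N$ under $\Phi$ are defined over one finite field, and they lie in a bounded family by Grothendieck's lemma [HL, 1.7.9]. So there are only finitely many.

Replacing $f$ by a multiple only extends the scalars of $\rho$. After doing so and replacing $N$ by an iterate, we may assume $\Phi(N)=N$. Then $M'=\bigoplus_{i<f} C^{-1}N_i$ is a Fontaine–Faltings submodule of $M$ on every chart that avoids a certain closed set of codimension at least two.

On these charts, $\mathbb D(M/M')\subset\mathbb D(M)$ is a $G_R$-stable subspace of codimension $\ell$. The identifications (F3) match these subspaces, because $M'$ is horizontal. Their common annihilator has dimension $\ell$, and it is $\rho(\pi)$-stable by Lemma 4. ∎

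**Proof of (2).** Mark the second flow by primes. A conjugating matrix spans a $\pi$-stable line in $\operatorname{Hom}(k^r,k^r)$. For suitable $n\geq1$, apply Proposition 3 to
$$\tau=\big(\operatorname{Hom}(k^r,k^r)^{\otimes r}\otimes\det\otimes({\det}')^{-1}\big)^{\otimes n}$$
and the cone over the Veronese variety. We get a line in the generic fibre of $\mathcal Hom(E_0,E_0')$ that is stable under the Higgs field. By nilpotence, the Higgs field kills it.

The saturation $\mathcal N$ of this line is a line bundle, and we have a nonzero Higgs map $E_0\otimes\mathcal N\to E_0'$. Applying $C^{-1}$ embeds $\mathrm{Fr}^*\mathcal N$ in $\mathcal Hom(V_0,V_0')$, as a subbundle outside codimension two. As before, the global section of Proposition 3 gives
$$r\deg\mathcal N+\deg E_0-\deg E_0'\ge0 .$$

So our map goes from a stable Higgs bundle to a semistable one of the same rank and no larger slope. It is therefore injective, and the slopes agree. Its determinant vanishes on an effective divisor of degree zero, so the map is an isomorphism. ∎

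**Proof of (3).** The flow started at $E_i$ has representation $\rho^{(p^i)}$. By (2) and primitivity, this is not conjugate to $\rho$ for $0<i<f$. Applying powers of Frobenius handles all other pairs. ∎

## 5. Generic discs: proof of A(4)–(5)

### A disc on which the cover splits

This construction allows $p=2$. Let $\varrho$ be a representation with finite image of the absolute Galois group of $\mathbb C_p(X)$, and suppose $\operatorname{ed}(\varrho;p)<\delta$. Then there are an extension $F'/\mathbb C_p(X)$ of degree prime to $p$ and a subfield $\mathbb C_p\subset F_0\subset F'$ of transcendence degree less than $\delta$, such that $\varrho$ is trivial over $F'\bar F_0$.

The local degrees of $F'$ over $F$ add up to $[F':\mathbb C_p(X)]$. So we can embed $F'$ in $L$ in such a way that $\hat F'=FF'$ has degree prime to $p$ over $F$. Then $\hat F'$ is a Gauss field. The space
$$\mathcal A=\Big\{a\in(\hat F')^d:\ \textstyle\sum a_i\partial_i\text{ kills }F_0\Big\}$$
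has codimension less than $\delta$.

Take an integral $a\in\mathcal A$, put $\partial=\sum a_i\partial_i$, and take $z\in\mathbb C_p^\times$ with $v(z)>e$. Since $v(n!)\le(n-1)e$ for $n\geq1$, the formula
$$\iota(y)=\sum_{n\ge0}\frac{z^n\,\partial^n y}{n!}\,Z^n$$
defines an isometric embedding $\hat F'\to L\langle Z\rangle$. It is the identity on $F_0$.

Let $F_1$ be the completion of $L(Z)$, a Gauss field over $L$ with coordinate $Z$. Let $L_1$ be its completed algebraic closure, and extend $\iota$ to $L\to L_1$. Every $\sigma\in G_{F_1}$ satisfies $\sigma\iota=\iota\sigma'$ for some $\sigma'\in G_{\hat F'}$. The field $\iota(\bar F_0)$ is algebraic over $F_0$, so it lies in the field of constants $L\subset F_1$. Hence $\sigma'$ fixes $\bar F_0$, and
$$\varrho(\sigma')=1\qquad\text{for all }\sigma\in G_{F_1}. \tag{5.1}$$
We write $c_Z$, $\gamma$ and $B_1$ for the objects of Section 2 attached to $F_1$.

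### Proof of (4)

The argument uses a single chart and does not use properness. Suppose $\operatorname{ed}(\rho;p)<\delta$. This persists after base change to $\mathbb C_p$, so the construction above applies.

*Choice of the disc.* The integral vectors of $\mathcal A$ reduce to a subspace of codimension less than $\delta$. So we can choose $a$ with $\sum_i\bar a_i\,\theta_j(\partial_i)\ne0$ for some $j$. Starting the flow at $E_j$ does not change $\ker\rho$. We may therefore assume
$$\textstyle\sum_i\bar a_i\Theta_i\ne0 .$$
Take $\eta$ from Lemma 2(a), and choose $z$ with $e<v(z)<e+\eta$. Note that $v(z)<1$. Put $\beta=e+v(z)$.

By (5.1), $G_{F_1}$ acts on $\mathbb D(M)$ through scalars in $\mathbb F_q^\times$. We replace $F_1$ by an extension of degree prime to $p$ so that it acts trivially.

*A lift adapted to the disc.* Consider the $k$-algebra maps $h':\kappa\to\mathcal O_{L_1}^\flat$ that lift $\iota$ modulo $p$. One of them is $\iota h$. Taylor's formula extends the maps $\iota\circ x_j$ to all such $h'$. This gives matrices $Y_{h'}$ satisfying (3.3), with $Y_{\iota h}=\iota(Y)$. Since the Galois action is trivial, (F2) gives
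$$\sigma(Y_{h'})\equiv_2Y_{\sigma h'}\qquad(\sigma\in G_{F_1}), \tag{5.2}$$
first for $h'=\iota h$, and then for every $h'$ by (3.3).

Modulo $p$, each $\iota(T_i)$ is a polynomial in $Z$. Lift its coefficients to $\mathcal O_L^\flat$ and substitute $Z^\flat$ for $Z$. This defines a lift $h_1$, which takes values in $B_1$ by étaleness. Put
$$Y_1=\iota(Y)\,U(\iota h,h_1),\qquad U=U(h_1,\gamma h_1)\in M_r(B_1).$$
By (5.2) and (3.3), $Y_1$ is invariant modulo $t^2$ under $\ker c_Z$, and $\gamma Y_1\equiv_2Y_1U$.

*The size of $U-1$.* We have $\iota(T_i)=T_i(1+za_iZ+\cdots)$, and the omitted coefficients have valuation greater than $v(z)$. Let $z'\in\mathcal O_{\mathbb C_p}^\flat$ lift $z$ modulo $p$. Each $u_i$ in the definition of $U$ is then $\lambda z'$ times an integral element with reduction $\bar a_iZ$.

By (3.2), $(U-1)/(\lambda z')$ is integral and reduces to $Z\sum\bar a_i\Theta_i\neq0$. So $v(U-1)=\beta$. The Higgs field lowers weights, so (3.2) also shows that the rows of $U-1$ of weight $p-2$ have valuation at least $\beta+1$.

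*The contradiction.* Apply Lemma 1 to the rows of $Y_1$, with $b=pe$ and $b'=2$. We obtain a matrix $Y_2$ with
$$Y_2\equiv_1Y_1,\qquad Y_2(U-1)\equiv_{pe}0 . \tag{5.3}$$

Let $n$ be a column of $U-1$ of valuation $\beta$. Modulo $t$, the matrix $U(\iota h,h_1)$ is the identity plus a matrix lowering weights. Hence $U(\iota h,h_1)\,n\equiv_{\beta+1}n'$ for a vector $n'$ of valuation $\beta$ whose entries of weight $p-2$ vanish. Thus $Y_2n\equiv_{\beta+1}\iota(Y)n'$. By Lemma 2(a),
$$v(\iota(Y)n')\le\beta+1-e-\eta=1+v(z)-\eta<pe .$$
Since $pe<\beta+1$, it follows that $v(Y_2n)<pe$. This contradicts (5.3). ∎

### Proof of (5)

By (1), the group $\Gamma=\rho(\pi)$ fixes no point of $\mathbb P^1(k)$. By (4) its order is divisible by $p$, since a Galois cover of degree prime to $p$ has essential dimension zero at $p$.

By Dickson's classification [Di], such a group is conjugate to $\mathrm{PSL}_2(\mathbb F_{q'})$ or $\mathrm{PGL}_2(\mathbb F_{q'})$ for a power $q'$ of $p$, or else $p=3$ and it is conjugate to a subgroup $A_5\subset\mathrm{PSL}_2(\mathbb F_9)$.

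In the last case (3) gives $q\le9$. As $A_5$ does not embed in $\mathrm{PGL}_2(\mathbb F_3)$, we get $q=9$, which is excluded.

In the other cases (3) gives $\mathbb F_q\subseteq\mathbb F_{q'}$. Comparing Sylow $p$-subgroups of $\Gamma\subseteq\mathrm{PGL}_2(\mathbb F_q)$ gives $q'\le q$. So $q'=q$, and $\Gamma$ has index at most two in $\mathrm{PGL}_2(\mathbb F_q)$. Hence it contains $\mathrm{PSL}_2(\mathbb F_q)$. ∎

## 6. Proof of Theorem B

The number $\delta$ is the generic rank of the Kodaira–Spencer map, which is the Higgs field of the graded Gauss–Manin connection. It suffices to prove the bound for almost all $p$ and all $n\ge1$, and for each fixed $p$ and all large $n$.

Shrink $X$ so that it is affine, has invertible étale coordinates, and has free Hodge bundles. Spread the family out over a finitely generated subring $\Lambda\subset\mathbb C$ that is smooth over $\mathbb Z$. After localizing $\Lambda$, we may assume that the fibres of $X$ are geometrically connected, that the relative Hodge cohomology is free with degenerate Hodge spectral sequence, and that the Kodaira–Spencer map has generic rank $\delta$ on every fibre.

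### Large primes

For almost all $p$, the ring $\Lambda$ has a $k$-point. This lifts to an embedding $\Lambda\to W$, because $\Lambda$ is smooth and $W$ has infinite transcendence degree. Extend it to an isomorphism $\mathbb C\cong\mathbb C_p$.

For large $p$, Faltings' relative comparison theorem [Fa1, Theorem 6.2] says that $M=H^j_{\rm dR}(\mathcal Y/X)/p$ is a Fontaine–Faltings module with weights in $[0,p-2]$, and that $\mathbb D(M)$ is dual to $R^jg_*\mathbb F_p=\mathbb H/p$. The proof of A(4) applies with $f=1$. Any field that splits $\mathbb H/p^n$ also splits $\mathbb H/p$, so that proof gives $\operatorname{ed}(\mathbb H/p^n;p)\ge\delta$ for all $n\ge1$.

### A fixed prime

Let $p$ be any prime. Embed $\Lambda$ in a finite extension of $\mathbb Q_p$ over which $X$ has a point, and again identify $\mathbb C$ with $\mathbb C_p$. Choose algebraic coordinates $T_i$ that identify an analytic neighbourhood of that point with the closed unit polydisc. Let $F$ be the completion of $\mathbb C_p(X)$ at the Gauss point of this polydisc. Let $\varrho$ be the representation on $\mathbb H\otimes\mathbb Z_p$, of rank $r$, and let $\Theta_i\in M_r(F)$ be the Kodaira–Spencer matrices of the $\partial_i$.

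By the relative de Rham comparison [Sc2, Theorem 8.8], the local system and the Higgs bundle become isomorphic over $\mathrm{gr}^0\mathcal O\mathbb B_{\rm dR}$, compatibly with Galois actions and Higgs fields. We trivialize Tate twists by $\varepsilon$. Evaluated at $L$, this ring is $L[y_1,\dots,y_d]$, with $\sigma y_i=y_i+c_i(\sigma)$ and Higgs operators $-\partial/\partial y_i$ [Sc2, Corollary 6.15]. So the matrix of the isomorphism is $Y\exp(-\sum y_i\Theta_i)$ for some $Y\in\mathrm{GL}_r(L)$, and
$$\sigma(Y)=\varrho(\sigma)^{-1}\,Y\exp\Big(\sum c_i(\sigma)\Theta_i\Big)\qquad(\sigma\in G_F). \tag{6.1}$$

Rescale a graded basis so that $v(\Theta_i)\ge3$ and $Y$ is integral. Put $b_1=-v(Y^{-1})$. The map $a\mapsto\sum a_i\Theta_i$ has rank $\delta$. By its Smith normal form, there is a constant $b_0$ such that, over any valued extension of $F$, every subspace of codimension less than $\delta$ contains an integral $a$ with $v(\sum a_i\Theta_i)\le b_0$. The constants $b_0$ and $b_1$ do not depend on $n$.

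Suppose that $n>b_1+2$ and $\operatorname{ed}(\mathbb H/p^n;p)<\delta$. Construct the disc of Section 5 for $\varrho\bmod p^n$, using such a vector $a\in\mathcal A$ and $z=p^2$.

Lift the coefficients of $\iota(T_i)\in\mathcal O_L\langle Z\rangle^\times$ to a $p$-adic null sequence in $W(\mathcal O_L^\flat)$, and substitute $[Z^\flat]$ for $Z$. This gives a unit $g_i\in W(\mathcal O_{L_1}^\flat)$. Let $\mathcal I$ be the kernel of Fontaine's map $W(\mathcal O_{L_1}^\flat)\to\mathcal O_{L_1}$. The module $\mathcal I/\mathcal I^2$ is free of rank one over $\mathcal O_{L_1}$, and $[\varepsilon]-1$ is $\zeta_p-1$ times a generator. So in $\mathcal I/\mathcal I^2$ we can write
$$[\iota T_i^\flat]/g_i-1=u_i\,([\varepsilon]-1),\qquad u_i\in L_1,\quad v(u_i)\ge-e .$$

The logarithmic derivative of $\iota(T_i)$ with respect to $Z$ is $z\,\iota(a_i)$. Applying $\sigma\in G_{F_1}$ to the last equation therefore gives
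$$\sigma u_i-u_i=c_i(\sigma')-c_Z(\sigma)\,zZ\,\iota(a_i). \tag{6.2}$$

Put
$$Y_1=\iota(Y)\exp\Big(-\sum u_i\,\iota(\Theta_i)\Big),\qquad \Psi=zZ\,\iota\Big(\sum a_i\Theta_i\Big).$$
Then $Y_1$ is integral and $v(Y_1^{-1})=-b_1$. By (5.1), (6.1) and (6.2),
$$\sigma Y_1\equiv_nY_1\exp(c_Z(\sigma)\Psi)\qquad(\sigma\in G_{F_1}).$$

The untilted form of Lemma 1, with $b=n-1$ and $b'=n$, gives $Y_2\equiv_{n-2}Y_1$ with $Y_2(\exp\Psi-1)\equiv_{n-1}0$. Since $n-2>b_1$, the matrix $Y_2$ is invertible and $v(Y_2^{-1})=-b_1$. Hence
$$n-1-b_1\le v(\exp\Psi-1)=v(\Psi)\le2+b_0 .$$
So $n\le b_0+b_1+3$. The bound therefore holds for all large $n$, which proves Theorem B. ∎

## References

[BF] P. Brosnan, N. Fakhruddin, *Fixed points, local monodromy, and incompressibility of congruence covers*, arXiv:2007.01752.

[Di] L. E. Dickson, *Linear groups, with an exposition of the Galois field theory*, Teubner, 1901.

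[Fa1] G. Faltings, *Crystalline cohomology and $p$-adic Galois-representations*, in Algebraic analysis, geometry, and number theory, Johns Hopkins Univ. Press, 1989, 25–80.

[Fa2] G. Faltings, *A $p$-adic Simpson correspondence*, Adv. Math. 198 (2005), 847–862.

[FKW1] B. Farb, M. Kisin, J. Wolfson, *The essential dimension of congruence covers*, arXiv:1901.09013.

[FKW2] B. Farb, M. Kisin, J. Wolfson, *Essential dimension via prismatic cohomology*, Duke Math. J. 173 (2024), 3059–3106.

[HL] D. Huybrechts, M. Lehn, *The geometry of moduli spaces of sheaves*, 2nd ed., Cambridge Univ. Press, 2010.

[LSZ] G. Lan, M. Sheng, K. Zuo, *Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups*, J. Eur. Math. Soc. 21 (2019), 3053–3112.

[LY] Z. Liu, J. Yang, *Geometric detection and finiteness of log crystalline local systems*, arXiv:2609.26318.

[LYZ] Z. Liu, J. Yang, K. Zuo, *Logarithmic crystalline representations*, arXiv:2504.14246.

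[Sc1] P. Scholze, *Perfectoid spaces*, Publ. Math. IHÉS 116 (2012), 245–313.

[Sc2] P. Scholze, *$p$-adic Hodge theory for rigid-analytic varieties*, Forum Math. Pi 1 (2013), e1.

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.

[SYZ] R. Sun, J. Yang, K. Zuo, *Projective crystalline representations of étale fundamental groups and twisted periodic Higgs–de Rham flow*, arXiv:1709.01485.

[SZ] M. Sheng, K. Zuo, *Periodic Higgs subbundles in positive and mixed characteristic*, arXiv:1206.4865.

[Ta] J. Tate, *$p$-divisible groups*, in Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158–183.
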